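# Localisation and heating of a kicked trapped ion at arbitrary kick strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the long-time dynamics of a trapped ion kicked by a Gaussian laser beam. For every Diophantine frequency we prove dynamical localisation at all kick strengths, however large, outside a set of Hausdorff dimension zero. The Diophantine condition is necessary: at every other frequency some smooth states heat almost ballistically. There is a second transition at Diophantine exponent 2. Below it the energy stays within a fixed multiple of its initial value, and above it no such bound holds. We also prove that all classical orbits are bounded exactly when the frequency is irrational, so that classical diffusion in this system is a transient.

## I. Introduction

Dynamical localisation has been observed in clouds of kicked cold atoms [1], and trapped ions have been proposed as a way to study quantum chaos with one particle [2,3]. Scott, Holmes and Milburn [3] considered an ion kicked by a Gaussian beam. For one frequency and one kick strength they found numerically that the classical energy diffuses, whereas the quantum energy levels off. We know of no rigorous result on localisation in their model.

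The stability of driven oscillators was raised by Enss and Veselić [4]. The proofs of pure point spectrum in [5–7] require a weak drive which is regular in time, and a set of frequencies selected in the course of the proof. For strong drives, Bambusi, Grébert, Maspero and Robert [8] showed that the energy grows more slowly than any power of time, but they too need smoothness in time, which excludes kicks. Shi and Wen [9] recently proved localisation at all couplings, for almost every frequency and phase, in a different system, the nearest-neighbour lattice model of the kicked rotor.

In this paper we treat kicks of any size at a prescribed frequency. Let $\omega$ be the angle through which the oscillator turns between kicks, let $\alpha=\omega/\pi$, and let $d(\cdot)$ be the distance to the nearest integer. Put

$$\tau=\inf\Big\{\nu:\ \inf_{j\ge1}j^\nu d(j\alpha)>0\Big\}\in[1,\infty],\qquad \sigma_*=\max(1,\tau/2).$$

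The frequency is *Diophantine* if $\tau<\infty$. Otherwise $\alpha$ is rational or Liouville. The value $\alpha=3-\sqrt5$ used in [3] has $\tau=1$. Our results are as follows.

- If $\tau<\infty$, the spectrum is pure point and every Schwartz state has bounded energy, outside a zero-dimensional set of kick strengths. For $\tau<2$ the bound is linear in the initial energy (Theorem 2).
- At every nonzero kick strength, $\sigma_*$ is the exact exponent by which energy can be amplified in polynomial time. If $\tau=\infty$, localisation fails (Theorems 3 and 4).
- All classical orbits are bounded if and only if $\alpha$ is irrational (Theorem 1).

Section II constructs a normal form for the classical map. Section III carries it over to the quantum map, where it produces barriers to the flow of energy. Section IV proves localisation and finds its limits, and Section V returns to the parameters of [3].

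## II. Classical Map

In dimensionless variables the Hamiltonian is

$$H=\frac\omega2(p^2+x^2)+kV(x)\sum_n\delta(t-n).$$

The Gaussian beam has $V=e^{-x^2}$. We allow any even Schwartz function $V\ge0$, $V\not\equiv0$, and write $c_V=(\pi\sqrt2)^{-1}\int V\,dx$. Set $x=\sqrt{2I}\cos\theta$ and $p=-\sqrt{2I}\sin\theta$. The map over one period is $\Phi=RK$, where $K(x,p)=(x,p-kV'(x))$ and $R$ is the rotation $\theta\mapsto\theta+\omega$.

Throughout, constants do not depend on the energy scale $M$ or on time. Except in the conclusions of Theorem 2 and in the heating results, they are uniform over bounded sets of kick strengths whenever that is needed.

If $\alpha$ is irrational and $q<q'$ are successive denominators of its continued fraction, then $d(q\alpha)<1/q'$, and $d(j\alpha)>1/(2q)$ for $0<j<q$. The points $j\alpha$, $0\le j<q$, are therefore $1/(2q)$-separated modulo 1. Since $|e^{ij\omega}-1|\ge|\sin j\omega|\ge2d(j\alpha)$,

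$$\sum_{0<|j|<q}|e^{ij\omega}-1|^{-1}\le Cq\log q. \tag{1}$$

Fix $0<\delta\le1/4$. We call $M$ *good* if $M^{1/2+\delta}\le q\le M^{1-\delta}$ for some denominator $q$.

**Lemma 1.** *Every irrational $\alpha$ has arbitrarily large good $M$. If $\sigma>\sigma_*$ and $\delta$ is small, then $[E,E^\sigma]$ contains a good $M$ for all large $E$. If $\tau<2$ and $\delta$ is small, every large $M$ is good.*

*Proof.* Let $q$ be the first denominator with $q\ge E^{1/2+\delta}$. Then $M=\max(E,q^{1/(1-\delta)})$ is good. For $\nu>\tau$, successive denominators obey $q'\le Cq^\nu$, so our $q$ is at most $CE^{\nu(1/2+\delta)}$. Take $\nu$ near $\tau$ and $\delta$ small. ∎

For large good $M$ put

$$r=\sqrt M,\qquad \varepsilon=\frac{q\log q}{M},\qquad\text{so that}\quad r^{-1}\le\varepsilon\le M^{-\delta}\log M.$$

Consider functions $A=\sum_jA_j(I)e^{ij\theta}$, depending on $M$ and supported in $M/4\le I\le4M$. With $w_j=1+|j|/r$, define two classes by requiring, for all $l$ and $L$,

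$$\begin{aligned}
\mathcal A:&\quad \sup_j\,w_j^L\sup_I|\partial^lA_j|\le C_{l,L}\,r^{-1}M^{-l},\\
\mathcal B:&\quad \sum_jw_j^L\sup_I|\partial^lA_j|\le C_{l,L}\,M^{-l}.
\end{aligned}\tag{2}$$

Then $\mathcal A\subset\mathcal B$. A Poisson bracket is a convolution in $j$, with one factor $|j|\le rw_j$ and one derivative in $I$. Using $w_{j+j'}\le w_jw_{j'}$ and $\ell^\infty*\ell^1\subset\ell^\infty$, we find

$$\{\mathcal A,\mathcal B\}\subset r^{-1}\mathcal A. \tag{3}$$

The bracket lands in the smaller class. Because of this, the small divisors will enter only through their sum (1).

In the variables $(r\theta,I/M)$, members of $\mathcal B$ have bounded derivatives of all orders, and the bracket is $r^{-1}$ times the standard one. The time-one map of $X\in\varepsilon r\mathcal B$ thus differs from the identity by $O(\varepsilon)$, with all derivatives. In the next lemma, $O(\varepsilon^m)$ refers to all derivatives in these variables. We write $U_P$ for the time-one map of a Hamiltonian $P(s)$, $0\le s\le1$. The proof uses time-dependent Lie transforms, as in [8].

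**Lemma 2.** *Let $M$ be large and good, let $P\in\mathcal A$ be real, and fix $m\geq1$. A composition $W$ of $m$ time-one maps, with generators in $\varepsilon r\mathcal B$, conjugates $RU_P$ to $RU_{Z+Y}$. Here $Z(s)$ has only the harmonic $j=0$, $Z-P_0\in\varepsilon\mathcal A$, and $Y(s)=O(\varepsilon^m)$.*

*Proof.* Suppose that after $n$ steps the Hamiltonian is $Z+Q+Y$, where $Z\in\mathcal A$ has only the zero harmonic, $Q\in\varepsilon^n\mathcal A$ and $Y=O(\varepsilon^m)$. Initially $Q=P$ and $Z=Y=0$.

Split $Q=Q_0+Q^\flat+Q^\sharp$ into the harmonics $j=0$, $0<|j|<q$ and $|j|\ge q$. In the last range $w_j\ge M^\delta$, so $Q^\sharp\in\varepsilon^{n+1}\mathcal A$. For $0<|j|<q$ define

$$X_j(s)=\frac1{e^{ij\omega}-1}\int_0^1Q_j(u)\,du+\int_0^sQ_j(u)\,du,$$

and let the other harmonics vanish. Then $X$ is real, $\partial_sX=Q^\flat$, and $X\in\varepsilon^{n+1}r\mathcal B$ by (1).

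At time $s$, change variables by the time-one map of $X(s)$. With $\mathcal L=\{\,\cdot\,,X\}$, the new Hamiltonian is

$$P^+=e^{\mathcal L}(Z+Q+Y)-\int_0^1e^{u\mathcal L}Q^\flat\,du. \tag{4}$$

Since $X(1)=X(0)\circ R$, the time-one map of $X(0)$ conjugates $RU_{Z+Q+Y}$ to $RU_{P^+}$. By (3), $\mathcal L$ sends $\mathcal A$ into $\varepsilon^{n+1}\mathcal A$. Taylor's formula with integral remainder gives

$$P^+=(Z+Q_0)+\Big[Q^\sharp+\sum_{l=1}^{m-1}\mathcal L^l\Big(\frac{Z+Q}{l!}-\frac{Q^\flat}{(l+1)!}\Big)\Big]+O(\varepsilon^m).$$

The square bracket lies in $\varepsilon^{n+1}\mathcal A$ and is the new $Q$. After $m$ steps we absorb it into $Y$. ∎

**Theorem 1.** *Fix $k\ne0$. All orbits of $\Phi$ are bounded if and only if $\alpha$ is irrational. If $\sigma>\sigma_*$, an orbit starting at action $I$ stays below $C(1+I)^\sigma$.*

Ortega [10] obtained invariant curves at every irrational rotation for small perturbations with a fixed angular profile. Here the profile narrows as the energy grows, which is why Lemma 2 is needed.

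We use Moser's small twist theorem [11,10]. For a fixed interval of $u$, there are $\ell$ and $\eta>0$ such that the map

$$(\theta,u)\mapsto(\theta+\omega+\gamma u+\gamma f,\ u+\gamma g),\qquad0<\gamma<1,$$

has an invariant curve around the annulus, provided $\|f\|_{C^\ell}+\|g\|_{C^\ell}<\eta$ and every simple closed curve around the annulus meets its image.

*Proof.* Let $\alpha$ be irrational. Choose a smooth $0\le\chi\le1$, supported in $(1/4,4)$ and equal to 1 on $[1/3,3]$, and put $P=k\chi(I/M)V(x)$.

For Schwartz $f$ we have $I\partial_If(x)=xf'(x)/2$ and $\int|f(x)|\,d\theta=O(1/r)$. Also $\partial_\theta^Lf(x)=\sum_{l\le L}f_l(x)p^l$, with each $f_l$ Schwartz. Integration by parts in $\theta$ now shows that $P\in\mathcal A$.

Apply Lemma 2, and set $y=I/M$ and $\zeta(y)=r\int_0^1Z(s,My)\,ds$. The conjugated map is

$$(\theta,y)\mapsto(\theta+\omega+r^{-3}\zeta'(y),\ y),$$

up to an error $O(r^\ell\varepsilon^m)$ in $C^\ell$. For large $m$ this is $o(r^{-3})$. On $1\le y\le2$,

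$$P_0=\frac k\pi\int_{x^2<2I}\frac{V(x)\,dx}{\sqrt{2I-x^2}},$$

so $\zeta(y)\to kc_Vy^{-1/2}$ as $M\to\infty$. All derivatives of $\zeta$ are bounded, so they converge too. We may therefore take $u=\zeta'(y)$ as a coordinate and $\gamma=r^{-3}$. The intersection property holds because the maps preserve area in the plane and fix the origin.

We obtain an invariant curve in $M/2<I<5M/2$. A kick changes $I$ by only $O(r)$ there, so the cut-off has no effect and the curve is invariant under $\Phi$. Its interior is invariant as well. Lemma 1 gives boundedness and the stated estimate.

Now let $\alpha=h/q$ in lowest terms. The map $\Phi$ is odd, and $\Phi^q=\pm K_{q-1}\cdots K_0$, where $K_j=R^{-j}KR^j$ moves a point by $|kV'(x\cos j\omega+p\sin j\omega)|$. For bounded $x$ and large $p$, the product sends $(x,p)$ to $(x,p-kV'(x))+O(p^{-2})$.

Start with a large momentum $p_0$, in the middle of an interval on which $-kV'\ge2v>0$. By induction, $p$ gains at least $v$ per application, while the total drift of $x$ is $O(1/p_0)$. The orbit escapes. ∎

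## III. Quantum Map

Let $\hbar$ be the dimensionless Planck constant. We rescale so that $[x,p]=i$, continue to write $V$ for $V(\sqrt\hbar\,x)$, and put $\kappa=k/\hbar$. Up to a phase the Floquet operator is

$$F=Re^{-i\kappa V},\qquad R=e^{-i\omega N},\qquad N=a^\dagger a,\quad a=(x+ip)/\sqrt2.$$

Write $e_n$ for the number states and $1_J$ for the projector onto $N\in J$. Put $\|\psi\|_\mu=\|(N+1)^{\mu/2}\psi\|$. The energy is measured by $\|\psi\|_1^2$, and the Schwartz states are those with all these norms finite.

The Hermite functions obey $|e_n(x)|\le Cn^{-1/4}$ for $|x|\le\sqrt n$. They also satisfy, locally uniformly,

$$e_n(x)=\Big(\frac{2}{\pi^2n}\Big)^{1/4}\big[\cos(\sqrt{2n+1}\,x-n\pi/2)+o(1)\big]$$

(see [12, §8.22]). It follows that

$$\|(1+x^2)^{-1/2}e_n\|\le C(n+1)^{-1/4},\qquad V_{nn}=(c_V+o(1))\,n^{-1/2}. \tag{5}$$

For Schwartz $f$, the $L$-fold commutator $\mathrm{ad}_N^Lf$ has the form $\sum_{l\le L}f_l(x)p^l$ with Schwartz $f_l$. Expanding $p^l$ in $a,a^\dagger$ and using (5) gives

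$$|m-n|^L|f_{mn}|\le C_L(m+1)^{-1/4}(n+1)^{L/2-1/4}. \tag{6}$$

We call an operator *negligible* if its norm is $O(M^{-L})$ for every $L$. We call it *local* if its two blocks joining $N\le c_1M$ and $N\ge c_2M$ are negligible for all fixed $0<c_1<c_2$. By (6), Schwartz functions are local. Hence so is $F$, because $e^{-i\kappa V}-1$ is Schwartz.

**Lemma 3.** *Let $0\le\chi\le1$ be a function of $N$ equal to 1 on $[M_1/3,3M_2]$, where $M_1\le M_2$. Put $F_\chi=Re^{-i\kappa\chi V\chi}$ and $J=[2M_1/5,5M_2/2]$. Then $(F-F_\chi)1_J$ and $1_J(F-F_\chi)$ are $O(M_1^{-L})$ for every $L$. If $M_1=0$ they are $O(M_2^{-L})$.*

*Proof.* By Duhamel's formula and taking adjoints, it is enough to bound

$$(V-\chi V\chi)e^{-isV}1_J=(1-\chi)Ve^{-isV}1_J+\chi V(1-\chi)(e^{-isV}-1)1_J$$

for $|s|\le|\kappa|$. Both terms are controlled by (6). ∎

To use Lemma 2 for matrices, set $A_j(n)=A_{n+j,n}$. We require both indices to lie in $[M/4,4M]$, extend by zero, and read $\partial$ in (2) as the forward difference in $n$. Such differences along diagonals were used for the oscillator in [7]. Members of $\mathcal B$ have bounded operator norm. Moreover,

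$$\begin{aligned}[A,B]_j(n)=\sum_{j_1+j_2=j}\Big\{&\big[A_{j_1}(n+j_2)-A_{j_1}(n)\big]B_{j_2}(n)\\&-A_{j_1}(n)\big[B_{j_2}(n+j_1)-B_{j_2}(n)\big]\Big\}.\end{aligned}$$

Each difference over $j$ sites gains a factor $|j|/M\le w_j/r$, so $[\mathcal A,\mathcal B]\subset r^{-1}\mathcal A$.

Let $\chi=\chi(N/M)$ be the cut-off of Section II. We check that $P=\kappa\chi V\chi$ lies in $\mathcal A$. For $m,n\in[M/5,5M]$ and $j=m-n$, (6) gives $|f_{mn}|\le C_Lr^{-1}w_j^{-L}$ for every Schwartz $f$. The identity $a^\dagger fa-\frac12(Nf+fN)=\frac14f''-\frac12xf'$ reads

$$f_{m-1,n-1}-f_{mn}=\frac{(\frac14f''-\frac12xf')_{mn}}{\sqrt{mn}}+\frac{j^2f_{mn}}{2\sqrt{mn}\,(\sqrt m+\sqrt n)^2}.$$

At fixed $j$, the $l$th differences of the two coefficients are $O(M^{-1-l}w_j^2)$. Induction on $l$, for all Schwartz $f$ at once, gives the bounds in (2). Multiplication by the cut-offs preserves them.

The proof of Lemma 2 now applies with $\mathcal L=i[X,\cdot\,]$ and remainders measured in operator norm. Indeed, the change of state $\psi\mapsto e^{iX(s)}\psi$ gives (4), and $X(1)=R^*X(0)R$. For each $L$, sufficiently many steps produce a unitary $W$ with

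$$WF_\chi W^*=\mathrm{diag}(e^{-i\lambda_n})+O(M^{-L}),\qquad\lambda_n=\omega n+\int_0^1Z_{nn}(s)\,ds. \tag{7}$$

**Lemma 4.** *Fix $L$ and let $M$ be large and good.*

*(a) $W$ is local. For $M/2\le n\le2M$, the vectors $u_n=W^*e_n$ satisfy*

$$Fu_n=e^{-i\lambda_n}u_n+O(M^{-L}),\qquad \frac{d\lambda_n}{d\kappa}=(c_V+o(1))\,n^{-1/2}.$$

*(b) There is a barrier at $M$. By this we mean an operator $0\le\Pi\le1$ with $\Pi e_n=e_n$ for $n<M/2$, $\Pi e_n=0$ for $n>2M$, and $\|[F,\Pi]\|\le CM^{-L}$.*

*Proof.* (a) If $X\in\varepsilon r\mathcal B$ is Hermitian, then $\|\mathrm{ad}_N^lX\|\le C_l\varepsilon r^{l+1}\le C_l(\varepsilon M)^l$ for $l\ge1$. Duhamel's formula and the Leibniz rule give the same bound for $e^{iX}$, and hence for $W$ and $F_\chi$. Their matrix elements are thus $O((\varepsilon M/|m-n|)^l)$ for every $l$, so both are local. Lemma 3 and (7) give the formula for $Fu_n$.

By construction, $\lambda_n-\omega n-\kappa V_{nn}$ is a polynomial in $\kappa$ whose degree is bounded independently of $M$. It is $O(\varepsilon/r)$ on bounded intervals, so its derivative is too. Now use (5).

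(b) By (7), $\tilde\Pi=W^*1_{N\le M}W$ commutes with $F_\chi$ up to $O(M^{-L})$. Put $J=[M/2,2M]$ and $\Pi=1_{N<M/2}+1_J\tilde\Pi1_J$. Since $W$ is local, $\Pi-\tilde\Pi$ is negligible.

Decompose $F-F_\chi$ into blocks according to $N<M/2$, $N\in J$ and $N>2M$. By Lemma 3 and locality, all blocks are negligible except the first and last diagonal ones. These two commute with $\Pi$. ∎

## IV. Localisation

We now come to the main result.

**Theorem 2.** *Let $\alpha$ be Diophantine. For all real $\kappa$ outside a set of Hausdorff dimension zero, $F$ has an orthonormal basis of Schwartz eigenfunctions, and $\sup_{t\in\mathbb Z}\|F^t\psi\|_\mu<\infty$ for every Schwartz state $\psi$ and every $\mu>0$. If $\tau<2$, then in addition*

$$\sup_{t\in\mathbb Z}\|F^t\psi\|_\mu\le C_{\mu,\kappa}\|\psi\|_\mu \tag{8}$$

*whenever the right side is finite.*

Decoupling by barriers and the exclusion of resonances are familiar from Anderson localisation [13]. What we must supply is a reason why resonances are rare when only $\kappa$ varies. Low states spend more time in the beam than high states, so their quasi-energies move faster with $\kappa$. The next lemma proves this even in the chaotic region.

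For a finite interval $J$, put $V_J=1_JV1_J$ and consider $F_J=Re^{-i\kappa V_J}$ on the range of $1_J$. This is an analytic family of unitary matrices, so its eigenphases $\lambda(\kappa)$ can be labelled analytically [14, Ch. II]. There is a corresponding orthonormal basis of eigenvectors $u$, with $F_Ju=e^{-i\lambda}u$ and

$$\lambda'=\langle u,Vu\rangle\in[0,\|V\|].$$

**Lemma 5.** *Let $\nu>\tau$, let $M\geq1$, and let $\kappa$ lie in a bounded interval.*

*(a) If $J=[0,M]$, then $\lambda'\ge cM^{-2\nu-1/2}$.*

*(b) If $J\subset[M,\infty)$, then $\lambda'\le CM^{-1/(4\nu+8)}$.*

*Proof.* (a) We have $\|(R-e^{-i\lambda})u\|\le|\kappa|\,\|V_Ju\|\le C\sqrt{\lambda'}$. The eigenvalues of $R$ on $J$ are $cM^{-\nu}$-separated. Hence $\|u-ze_n\|\le CM^\nu\sqrt{\lambda'}$ for some $n\in J$ and $|z|=1$. Applying $V^{1/2}$ gives $\sqrt{V_{nn}}\le CM^\nu\sqrt{\lambda'}$. Every $V_{nn}$ is positive, so (5) gives $V_{nn}\ge cM^{-1/2}$.

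(b) Let $t\ge1$ and $Y=1_JR^t$. From $R^{-t}xR^t=x\cos\omega t+p\sin\omega t$ we get

$$\sin(\omega t)\,Yp=xY-\cos(\omega t)\,Yx+[1_J,x]R^t.$$

The commutator has at most four nonzero entries. They sit at the ends $n$ of $J$ and have size $O(\sqrt n)$. By (5), the right side is therefore uniformly bounded once multiplied by $V$ on both sides. Since $|\sin\omega t|\ge ct^{-\nu}$, and $V'$ and $xV$ are bounded, we obtain $\|VYVa^\dagger\|\le Ct^\nu$. Writing $1_J=a^\dagger(aN^{-1}1_J)$ gives

$$\|V_JR^tV_J\|\le Ct^\nu M^{-1/2}.$$

The expansion $F_J^t=R^t+\sum_{j=1}^tR^j(e^{-i\kappa V_J}-1)F_J^{t-j}$ then yields $\|V_JF_J^tV_J\|\le Ct^{\nu+1}M^{-1/2}$.

Take $T=\lceil M^{1/(2\nu+4)}\rceil$ and define $S\psi=(V_JF_J^t\psi)_{0\le t<T}$. The blocks of $SS^*$ are $V_JF_J^{t-t'}V_J$, so $\|S\|\le C$ by Schur's test. For an eigenvector this says $T\|V_Ju\|^2\le C$. Finally, $\lambda'\le\|V_Ju\|$. ∎

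*Proof of Theorem 2.* It suffices to treat $\kappa$ in a bounded interval. Fix $\nu>\tau$, put $D=2\nu+1$, and choose $b>0$ with

$$b\nu(4\nu+1)<\frac1{8\nu(\nu+2)}. \tag{9}$$

Call a pair $(n,m)$ *distant* if $n\le m^b$, or if $\tau<2$ and $n\le m/2$.

*Step 1: approximate eigenvectors.* Fix $L$. We claim that each distant pair with $m$ large has expansions

$$\begin{aligned}e_n&=\sum_lv_l+O(m^{-L}),&Fv_l&=e^{-i\lambda_l}v_l+O(m^{-L}),\\
e_m&=\sum_j\tilde v_j+O(m^{-L}),&F\tilde v_j&=e^{-i\tilde\lambda_j}\tilde v_j+O(m^{-L}).\end{aligned}\tag{10}$$

Each sum has at most $m^D$ terms, of norm at most 1. The phases are smooth in $\kappa$ and satisfy

$$m^{-D}\le\lambda_l'-\tilde\lambda_j'\le C. \tag{11}$$

First let $n\le m^b$. Lemma 1 with $\sigma=\nu$ supplies good scales

$$M_0\in[m^{2b},m^{2b\nu}],\qquad M_1\in[m^{1/(2\nu)},m^{1/2}],\qquad M_2\in[m^2,m^{2\nu}].$$

Take barriers $\Pi_0,\Pi_1,\Pi_2$ at these scales, with commutators $O(m^{-L})$.

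Let $u_l$ be the eigenvectors of $F_J$ for $J=[0,3M_0]$, and put $v_l=\langle u_l,e_n\rangle\Pi_0u_l$. These vectors sum to $\Pi_0e_n=e_n$. By Lemmas 3 and 4,

$$F\Pi_0u_l=\Pi_0F_Ju_l+O(m^{-L}),$$

which gives the first line of (10). For the second line, use $J=[M_1/3,3M_2]$ and replace $\Pi_0$ by $\Pi_2-\Pi_1$. This operator has norm at most 1, fixes $e_m$, and vanishes outside $[M_1/2,2M_2]$. By Lemma 5,

$$\lambda_l'\ge cm^{-b\nu(4\nu+1)},\qquad\tilde\lambda_j'\le Cm^{-1/(8\nu(\nu+2))},$$

and (11) follows from (9).

Next let $\tau<2$ and $m^b<n\le m/2$. Both $n$ and $m$ are good. Use Lemma 4(a) with $M=n$, and put $v_l=\langle u_l,e_n\rangle u_l$ for $|l-n|\le n/10$. The omitted terms are negligible because $W$ is local. Do the same with $M=m$. Since $n>m^b$, all errors can be made $O(m^{-L})$. Moreover,

$$\lambda_l'\ge(c_V-o(1))(0.55m)^{-1/2},\qquad\tilde\lambda_j'\le(c_V+o(1))(0.9m)^{-1/2},$$

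so (11) holds again.

*Step 2: exclusion of resonances.* Since $\langle\tilde v_j,F^tv_l\rangle=\langle F\tilde v_j,F^tFv_l\rangle$, (10) implies

$$|e^{i\lambda_l}-e^{i\tilde\lambda_j}|\;|\langle\tilde v_j,F^tv_l\rangle|\le Cm^{-L}\qquad\text{for all }t. \tag{12}$$

Fix $A>D$. By (11), the set of $\kappa$ on which the first factor is below $m^{-A}$ is covered by $O(1)$ intervals of length $O(m^{D-A})$. For each $m$ there are $O(m^{2D+1})$ triples $(n,l,j)$. The values of $\kappa$ covered for infinitely many $m$ therefore form a set of Hausdorff dimension at most $(2D+2)/(A-D)$. The union of these sets over integer $L$ has the same bound.

Outside this union, (10) and (12) give $|\langle e_m,F^te_n\rangle|\le Cm^{2D+A-L}$ for every $L$ and all large $m$. Renaming $L$,

$$\sup_t|\langle e_m,F^te_n\rangle|\le C_{L,\kappa}(1+m)^{-L}\quad\text{for all }L\text{ and all distant pairs.} \tag{13}$$

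Statement (13) does not involve $A$. Letting $A\to\infty$ shows that it fails only on a set of dimension zero.

*Step 3: consequences.* Combining (13) with the trivial bound 1 for $n>m^b$ gives, for all $m$, $n$ and $t$,

$$|\langle e_m,F^te_n\rangle|\le C_{L,\kappa}(1+m)^{-L}(1+n)^{L/b}.$$

The orbit of a Schwartz state is thus bounded in every $\|\cdot\|_\mu$, and so is precompact in $L^2$. States with precompact orbits lie in the point spectral subspace [4], so the spectrum is pure point. The eigenprojections are the strong limits of $T^{-1}\sum_{0\le t<T}e^{i\lambda t}F^t$, so they preserve the Schwartz space. Orthonormalising the projected number states gives the required basis.

If $\tau<2$, let $\Delta_j$ project onto $2^j\le N+1<2^{j+1}$. Use (13) for $l\ge j+2$ and unitarity otherwise. This gives

$$2^{\mu(l-j)/2}\|\Delta_lF^t\Delta_j\|\le C\,2^{-\mu|l-j|/2},$$

and Schur's test proves (8). ∎

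The barriers alone give a bound with no exceptional kick strengths.

**Theorem 3.** *Let $\alpha$ be Diophantine, $\kappa$ any real number and $\sigma>\sigma_*$. For every $L$ and all large $E$,*

$$\|1_{N\ge E^\sigma}F^t1_{N\le E}\|\le C_L|t|E^{-L}.$$

*For every Schwartz state, $\|F^t\psi\|_\mu=O(|t|^\eta)$ for all $\mu,\eta>0$.*

*Proof.* By Lemma 1 there is a barrier $\Pi$ with $2E<M<E^\sigma/2$. The operator in question equals $1_{N\ge E^\sigma}[F^t,\Pi]1_{N\le E}$, which proves the first claim. For Schwartz $\psi$ it follows that $\|1_{N\ge E^\sigma}F^t\psi\|\le C_L(1+|t|)E^{-L}$. With $L$ large, the levels above any fixed positive power of $|t|$ contribute $O(1)$ to $\|F^t\psi\|_\mu$. ∎

We now show that the conditions on $\tau$ cannot be relaxed.

**Theorem 4.** *Let $\kappa\ne0$.*

*(a) If $\alpha$ is irrational and $1<\sigma<\tau/2$, there are arbitrarily large $E$, and times $t\le E^C$, with*

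$$\|1_{N\ge E^\sigma}F^t1_{N\le E}\|\ge\tfrac12.$$

*In particular, (8) fails for every $\mu>0$ when $\tau>2$.*

*(b) If $\alpha$ is rational or Liouville, a residual set of Schwartz states satisfies*

$$\limsup_{t\to\infty}\frac{\log\|F^t\psi\|_1^2}{\log t}=2.$$

Instability near rational frequencies goes back to Casati and Guarneri [15] for the rotor, and positive commutators were used for resonant oscillators by Maspero [16]. The threshold $\tau=2$ comes from the following quantitative version of the escaping orbit in Theorem 1.

**Lemma 6.** *Given $\kappa\neq0$ and $\gamma>0$, there are $c,C>0$ with the following property. Suppose $h/q$ is in lowest terms, $|q\alpha-h|\le\Lambda^{-2}$ and $\Lambda\ge Cq^{1+\gamma}$. Then some unit Schwartz state has $\|\psi\|_\mu\le C_\mu q^{\mu(1+\gamma)}$ for all $\mu\geq0$, and*

$$\|1_{N+1\ge cs^2}F^{qs}\psi\|\ge\tfrac23\qquad\text{for integers }0\le s\le c\Lambda.$$

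*Proof.* Put $\beta=\pi(q\alpha-h)$, $x_j=x\cos j\omega+p\sin j\omega$ and $K_j=e^{-i\kappa V(x_j)}$. Up to a power of the parity operator, which commutes with $F$ and $N$, the operator $F^q$ equals

$$G=e^{-i\beta N}K_{q-1}\cdots K_1K_0.$$

Choose $g\in C_c^\infty$, with $0\le g\le1$, equal to 1 on some interval and supported where $-\kappa V'\ge2v>0$. Choose a smooth step $\phi$ rising from 0 to 1, with $\phi'=\xi^2$ for a smooth real $\xi$ supported in $[1,2]$. Define

$$\rho_s=C_0q^{1+\gamma}+vs,\qquad A_s=g(x)\big[\phi(p/\rho_s)-\phi(p/\Lambda)\big]g(x).$$

We take $C\ge4C_0$ and $c$ small, so that $\rho_s\le\Lambda$. The middle factor then lies between 0 and 1 and is supported in $[\rho_s,2\Lambda]$. We estimate the effect of each factor of $G$ on $A_{s+1}$, with constants independent of $C_0$, $q$ and $\Lambda$.

*The residual rotation.* Since $g$ has compact support, $\|[N,A_{s+1}]\|=O(\Lambda)$. Conjugation by $e^{-i\beta N}$ therefore changes $A_{s+1}$ by $O(1/\Lambda)$.

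*The kicks with $0<j<q$.* Here $|\sin j\omega|\ge1/q$. In $V(x_j)g(x)p^l$, move the powers of $p$ to the left of $g$ and substitute $p=(x_j-x\cos j\omega)/\sin j\omega$. Then order the powers of $x_j$ to the left of those of $x$, using $[x,x_j]=i\sin j\omega$. This shows that $\|V(x_j)gp^l\|\le C_lq^l$. Each of these kicks thus changes $A_{s+1}$ by $O((q/\rho_s)^l)$.

*The kick $K_0$.* Fourier transforming $\phi'$ and applying Taylor's formula gives

$$[\phi(p/\rho),f(x)]=-i\rho^{-1}f'\,\phi'(p/\rho)+O(\rho^{-2})$$

for smooth $f$ with bounded derivatives. Similarly $[\xi(p/\rho),f]=O(\rho^{-1})$. Write $\xi_s=\xi(p/\rho_s)$. Taylor's formula in $\rho$ gives

$$\phi(p/\rho_{s+1})\ge\phi(p/\rho_s)-2v\rho_s^{-1}\xi_s^2-O(\rho_s^{-2}).$$

Taking $f=K_0$ in the commutator formula, we find

$$g\big[K_0^*\phi(p/\rho_{s+1})K_0-\phi(p/\rho_s)\big]g\ \ge\ \rho_s^{-1}\xi_s\,g(-\kappa V'-2v)g\,\xi_s-O(\rho_s^{-2}).$$

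The first term on the right is nonnegative. The same commutator formula shows that $K_0$ changes $\phi(p/\Lambda)$ by $O(1/\Lambda)$.

Altogether,

$$G^*A_{s+1}G\ge A_s-C_l\big(\Lambda^{-1}+\rho_s^{-2}+q^{l+1}\rho_s^{-l}\big).$$

Choose $l\geq2$ with $\gamma(l-1)\ge2$. Summed over $s<c\Lambda$, the errors are $O(c+1/C_0)$, which we make less than $1/4$.

Take $\psi=e^{3i\rho_0x}\varphi$, where $\varphi\in C_c^\infty$ is a fixed unit vector with $g\varphi=\varphi$. It has the stated norms, and $\langle\psi,A_0\psi\rangle\ge3/4$ for large $C_0$. Hence

$$\|1_{p\ge\rho_s}\,g\,G^s\psi\|^2\ge\langle G^s\psi,A_sG^s\psi\rangle\ge\tfrac12.$$

On the other hand, $\|1_{p\ge\rho_s}\,g\,1_{N+1<cs^2}\|=O(\sqrt c\,s/\rho_s)=O(\sqrt c)$. Since $1/\sqrt2>2/3$, the lemma follows for small $c$. ∎

*Proof of Theorem 4.* (a) Choose $\gamma>0$ and $\nu$ with $\sigma(2+3\gamma)<\nu<\tau$. Infinitely many reduced fractions satisfy $|q\alpha-h|\le q^{-\nu}$. Apply Lemma 6 with $\Lambda=q^{\nu/2}$ and $s=\lfloor c\Lambda\rfloor$, and put $E=q^{2+3\gamma}$. As $q\to\infty$, we have $\|1_{N>E}\psi\|\to0$ and $s^2/E^\sigma\to\infty$, while $t=qs\le E^\nu$. This proves (a).

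(b) Fix $0<\eta<1$, and suppose that $\|F^t\psi\|_1=O(t^{1-\eta})$ on a non-meagre subset of the Schwartz space. The Banach–Steinhaus theorem gives $C'$ and $\mu$ with

$$\|F^t\psi\|_1\le C'(1+t)^{1-\eta}\|\psi\|_\mu$$

for all Schwartz $\psi$ and all $t\geq0$. Insert the state of Lemma 6 with $s=\lfloor c\Lambda\rfloor$. Every admissible $\Lambda$ is then bounded by a constant times a fixed power of $q$. This makes $\alpha$ Diophantine, a contradiction.

Taking a sequence $\eta\to0$ shows that the upper limit is at least 2 on a residual set. It cannot exceed 2, because each kick changes $(\|x\psi\|^2+\|p\psi\|^2)^{1/2}$ by a bounded amount and the rotation preserves it. ∎

## V. Discussion and Conclusion

What do these results say about the frequency $\omega=\pi(3-\sqrt5)$ of [3]? Here $\tau=1$. For each $\hbar$, and all $k$ outside a zero-dimensional set, the ion is localised for all time, and its energy never exceeds a fixed multiple of the initial energy. This covers the ground state and every other state of finite energy.

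The classical ion does not heat indefinitely either. By Theorem 1, the mean energy of a Gaussian ensemble is bounded for every $k$, including $k=8$. The diffusion seen in [3] must therefore stop. This is consistent with those finite-time computations, and interference may well make the quantum energy saturate far below the classical level. Our constants are not explicit and do not compare the two levels.

The threshold $\tau=2$ has a simple picture. Near $\alpha=h/q$ the beam appears in the rotating frame as $q$ strips through the origin, which separate at energy about $q^2$. An ion can run along one strip until the detuning pushes it off, at energy about $1/|q\alpha-h|$. Such runs raise the energy to a higher power only when the detuning is much smaller than $q^{-2}$.

Some questions remain open. We do not know whether the exceptional set in Theorem 2 is empty, and we cannot test a given kick strength for membership. At exactly $k=8$ with $\hbar=0.2$ or $0.5$, what we have proved is the sub-polynomial bound of Theorem 3. We have also not decided whether (8) holds at $\tau=2$, or whether the ground state itself heats at Liouville frequencies.

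## References

[1] F. L. Moore, J. C. Robinson, C. F. Bharucha, B. Sundaram and M. G. Raizen, Phys. Rev. Lett. **75**, 4598 (1995).

[2] S. A. Gardiner, J. I. Cirac and P. Zoller, Phys. Rev. Lett. **79**, 4790 (1997).

[3] A. J. Scott, C. A. Holmes and G. J. Milburn, "Quantum and classical chaos for a single trapped ion", arXiv:chao-dyn/9903012.

[4] V. Enss and K. Veselić, Ann. Inst. H. Poincaré A **39**, 159 (1983).

[5] M. Combescure, Ann. Inst. H. Poincaré Phys. Théor. **47**, 63 (1987).

[6] W.-M. Wang, Commun. Math. Phys. **277**, 459 (2008); B. Grébert and L. Thomann, Commun. Math. Phys. **307**, 383 (2011).

[7] Z. Liang and Z. Wang, arXiv:2111.11679; E. Haus and Z. Wang, arXiv:2509.01484.

[8] D. Bambusi, B. Grébert, A. Maspero and D. Robert, J. Eur. Math. Soc. **23**, 557 (2021), arXiv:1706.09708.

[9] Y. Shi and L. Wen, arXiv:2611.18320.

[10] R. Ortega, "Invariant curves of mappings with averaged small twist", Adv. Nonlinear Stud. **1**, 14 (2001).

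[11] J. Moser, Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II, 1 (1962).

[12] G. Szegő, *Orthogonal Polynomials*, 4th ed. (American Mathematical Society, 1975).

[13] J. Fröhlich, F. Martinelli, E. Scoppola and T. Spencer, Commun. Math. Phys. **101**, 21 (1985); B. Simon and T. Spencer, Commun. Math. Phys. **125**, 113 (1989).

[14] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed. (Springer, 1976).

[15] G. Casati and I. Guarneri, Commun. Math. Phys. **95**, 121 (1984).

[16] A. Maspero, "Growth of Sobolev norms in linear Schrödinger equations as a dispersive phenomenon", Adv. Math. **411**, 108800 (2022).
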